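\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title[Transmission problems of $p$-Laplace type]{$C^{1,\gamma}$-regularity for transmission problems of $p$-Laplace type with jumping exponent or touching interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Transmission problems for the $p$-Laplacian with $C^{1,\beta}$-interfaces are considered in any dimension, and the gradient of a variational solution is shown to be H\"older continuous up to the interfaces. For a single interface, the exponent,\ the coefficients, and the flux may all jump, and no relation between the two exponents is needed. For a common exponent, the interfaces may touch and the estimate does not depend on their mutual distance. This extends the interior gradient bound of Li and Vogelius to all $p\in(1,\infty)$.
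\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%

The gradient of a $p$-harmonic function is H\"older continuous. The question addressed here is whether this remains true up to an interface between two power-law materials, in particular when their exponents differ or when several interfaces touch.

We first describe the geometry. Let $n\ge2$, $m\ge1$, and $\beta\in(0,1)$, and write $x=(x',x_n)\in\R^{n-1}\times\R$. Functions $\varphi_1\le\dots\le\varphi_m$ in $C^{1,\beta}(\R^{n-1})$ divide the unit ball into the layers
$$
\Omega_j:=\{x\in B_1\,:\,\varphi_j(x')<x_n<\varphi_{j+1}(x')\}\,,\qquad 0\le j\le m\,,
$$
where $\varphi_0:=-\infty$ and $\varphi_{m+1}:=\infty$. The graphs may partly coincide, so a layer may be disconnected and have cusps. Let $\mathcal S$ be the set of symmetric $n\times n$-matrices with eigenvalues in $[1/\Lambda,\Lambda]$. To $\Omega_j$ we attach
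$$
p_j\in(1,\infty)\,,\qquad A_j\in C^\beta(\bar B_1,\mathcal S)\,,\qquad f_j\in C^\beta(\bar B_1,\R^n)\,,
$$
and we set $(p,A,f):=(p_j,A_j,f_j)$ in $\Omega_j$. Let $K$ be a bound for the norms of all $\varphi_j$, $A_j$, and $f_j$ in these spaces. We study the transmission problem
\begin{equation}\label{eq}
\dv a_{p,A}(\nabla u)=\dv f\quad\text{in }B_1\,,\qquad a_{p,A}(\xi):=(A\xi\cdot\xi)^{(p-2)/2}A\xi\,.
\end{equation}
A variational solution is a function $u\in W^{1,1}(B_1)$ which satisfies \eqref{eq} in the sense of distributions and for which
$$
N_0:=1+\sum_{j=0}^m\|\nabla u\|_{L^{p_j}(\Omega_j)}<\infty\,.
$$
The model case is $\dv(\sigma|\nabla u|^{p-2}\nabla u)=0$ with piecewise constant $\sigma$ and $p$.

Two obstacles stand in the way of the interior theory \cite{DB83}. It relies on all first derivatives of $u$ solving the linearized equation, whereas only the tangential ones do so across an interface. The ellipticity of that equation nevertheless depends on the normal derivative. In addition, if the exponent or the flux jumps, the ratio between the ellipticities of the two sides depends on the solution and on the scale, and it admits no bound.

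Problem \eqref{eq} describes composite materials, for which one wants to know whether the field concentrates between nearby inclusions. For $p\equiv2$, Li and Vogelius \cite{LV00} proved piecewise $C^{1,\gamma}$-estimates that are independent of the distance between the interfaces. We refer to \cite{LN03,Do12} for systems, to \cite{CKV86} for laminates, and to \cite{CSS21} for a prescribed jump of the flux. Uniformly elliptic nonlinear problems are treated in \cite{BK16} in divergence form and, recently, in \cite{Er26} in non-divergence form. Less is known for $p\ne2$. Kim \cite{Ki18} obtained Calder\'on-Zygmund estimates for equations of $p$-Laplace type which are measurable in one variable. Bianca, Pimentel, and Urbano \cite{BPU24} proved that $\nabla u\in BMO$ for a degenerate operator and a bounded jump of the flux. For two arbitrary exponents and a Lipschitz interface, Acerbi and Fusco \cite{AF94} established higher integrability of $\nabla u$ and H\"older continuity of $u$. Gradient blow-up for the $p$-Laplacian between perfectly conducting or insulating inclusions is analyzed in \cite{GN12,DYZ23}. As far as we know, continuity of the gradient up to the interface has remained open for $p\neq 2$ and $n\ge3$, even for two constant conductivities separated by a hyperplane. Our first result settles the case of one interface.

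\begin{theorem}\label{T1}
Let $m=1$ and let $p_0,p_1\in(1,\infty)$ be arbitrary. There are $\gamma=\gamma(n,p_0,p_1,\Lambda,\beta)>0$ and $C=C(n,p_0,p_1,\Lambda,\beta,K)$ such that every variational solution to \eqref{eq} satisfies
\begin{equation}\label{main}
\|\nabla u\|_{C^\gamma(\Omega_j\cap B_{1/2})}\le CN_0\,,\qquad 0\le j\le m\,.
\end{equation}
\end{theorem}

\begin{remark}
A prescribed $C^\beta$-jump of the flux is obtained by taking $f_0=0$ and $f_1=g(x')e_n$. A source term in $L^s$ with $s>n$ is also of the form $\dv f$ with $f$ H\"older continuous.
\end{remark}

The second result is the counterpart of \cite{LV00} for the $p$-Laplacian.

\begin{theorem}\label{T2}
Let $m\ge1$, $p_0=\dots=p_m=p\in(1,\infty)$, and $f_0=\dots=f_m$. Then every variational solution to \eqref{eq} satisfies \eqref{main} with $\gamma=\gamma(n,p,\Lambda,\beta)>0$ and $C=C(n,p,\Lambda,\beta,K,m)$.
\end{theorem}

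We do not determine the best $\gamma$, and we do not treat touching interfaces across which the exponent jumps.

The starting point is the argument of Lauren\c cot and Walker \cite{LW21} for a linear problem in the plane with a pinching layer. They use that the tangential derivative $F$ and the flux $G$ both belong to $H^1$ across the interface, and that the Jacobian of $(F,G)$ has integral zero. This gives second-order estimates which do not see the thickness of the layer. The same pair underlies the linear theory of laminates \cite{CKV86,Do12}.

In Section~\ref{S41} we use this idea in a nonlinear way. The ellipticity of the linearized equation is comparable to a function of $(F,G)$, so that we may divide the test function by it. As a result, the mean oscillation of the normal part of the gradient is bounded by the oscillation of $F$ alone. The coefficients of the equation for $F$ are then controlled in every $L^s$, without any pointwise bound on $\partial_nu$. This is enough for De Giorgi's method, which we carry out in Section~\ref{S42} and Appendix~\ref{App}. It draws on DiBenedetto's alternative \cite{DB83} and on Trudinger's treatment of integrable ellipticity \cite{Tr71}, and contains a two-stage iteration that is insensitive to the contrast between the sides. Laminates are dealt with in Section~\ref{S43}. In Section~\ref{S44}, a large contrast is handled by comparison with a Neumann problem on one side and by Krylov's boundary estimate on the other, the latter being used as in \cite{Li88}. Curved interfaces are reached in Section~\ref{S5} by perturbation, with the geometric approximation of \cite{LV00} and a reflection in the spirit of \cite{AF94}.

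For flat interfaces the method gives more, and we record this separately. Given $p$, $A\in\mathcal S$, a unit vector $\bn$, and $\xi\in\R^n$, let $\mathcal Z=\mathcal Z(A,\bn,\xi)$ be the unique vector with
\begin{equation}\label{defZ}
\mathcal Z-\xi\in\R\bn\,,\qquad |\mathcal Z|^{p-2}\mathcal Z\cdot\bn=a_{p,A}(\xi)\cdot\bn\,.
\end{equation}
It encodes the tangential part of $\xi$ and the flux.

\begin{theorem}\label{T3}
\begin{itemize}
\item[(a)] Let $p\in(1,\infty)$, let $A=A(x_n)\in\mathcal S$ be measurable, and let $h\in W^{1,p}(B_r)$ solve $\dv a_{p,A}(\nabla h)=0$. There are $\alpha,C>0$ depending only on $n,p,\Lambda$ such that
$$
\sup_{B_{r/2}}|\nabla h|+r^\alpha[\mathcal Z(A,e_n,\nabla h)]_{\alpha;B_{r/2}}\le C\fint_{B_r}|\nabla h|\,.
$$
\item[(b)] Let $\sigma>0$, $p>1$, $A\in\mathcal S$, and $f$ take constant values $\sigma_\pm,p_\pm,A_\pm,f_\pm$ in $B_r^\pm$. Let $h\in W^{1,1}(B_r)$ with $|\nabla h|^p\in L^1(B_r)$ solve $\dv(\sigma a_{p,A}(\nabla h))=\dv f$. There are $\alpha,C>0$ depending only on $n,p_\pm,\Lambda$, and not on $\sigma_\pm$ or $f_\pm$, such that
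$$
\sup_{B_{r/2}}|\nabla h|+r^\alpha[\nabla h]_{\alpha;B^\pm_{r/2}}\le C\fint_{B_r}|\nabla h|\,.
$$
\end{itemize}
\end{theorem}

\medskip
\paragraph{\textbf{Notation}}
We set $\Sigma:=\{x_n=0\}$, $E^\pm:=E\cap\{\pm x_n>0\}$, and $Rx:=(x',-x_n)$. The even extension of the restriction of a function $\phi$ to $\{x_n>0\}$ is $\phi^*$. The mean of $Y$ over $E$ is $(Y)_E=\fint_EY$, and $[Y]_{\alpha;E}$ is its H\"older seminorm. The index $k$ always runs from $1$ to $n-1$, and $\nabla':=(\partial_1,\dots,\partial_{n-1})$.

%%%%%%%%%%%%%%%%
\section{The Structure Conditions}\label{S2}
%%%%%%%%%%%%%%%%

The a priori estimates are derived in a class of regularized operators. Fix $\vartheta\in(0,1)$ and $L\ge1$. A \emph{weight} is a continuous function $w$ on $[0,\infty)$ with $0<\inf w\le\sup w<\infty$ and
\begin{equation}\label{w}
(t/s)^{-\vartheta}\le \frac{w(t)}{w(s)}\le(t/s)^L\,,\qquad 0<s\le t\,.
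\end{equation}
The class $\mathcal A(w)$ consists of all $a\in C^\infty(\R^n,\R^n)$ with $a(0)=0$ and
\begin{equation}\label{a}
Da(\xi)\zeta\cdot\zeta\ge L^{-1}w(|\xi|)|\zeta|^2\,,\qquad |Da(\xi)|\le Lw(|\xi|)\,.
\end{equation}
A constant is \emph{universal} if it depends only on $n$, $\vartheta$, and $L$. The constants $c$ and $C$ in this section, in Sections~\ref{S41}--\ref{S44}, and in the appendix are universal unless stated otherwise.

The mean of $w(|\cdot|)$ over the segment $[\zeta,\xi]$ is comparable to $w(|\zeta|+|\xi-\zeta|)$ because $\vartheta<1$. Hence, with $t=|\xi-\zeta|$,
\begin{equation}\label{mon}
(a(\xi)-a(\zeta))\cdot(\xi-\zeta)\ge c\,w(|\zeta|+t)t^2\,,\qquad |a(\xi)-a(\zeta)|\le Cw(|\zeta|+t)t\,.
\end{equation}
Moreover, \eqref{w} implies
\begin{align}
(1+|\xi-\zeta|)^{-L}&\le\frac{w(|\xi|+1)}{w(|\zeta|+1)}\le(1+|\xi-\zeta|)^{L}\,,\label{w1}\\
\min\{t^{L+1},t^{1-\vartheta}\}&\le\frac{t\,w(s+t)}{w(s+1)}\le(1+t)^{L+1}\,,\qquad s,t\ge0\,.\label{w2}
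\end{align}

\begin{lemma}\label{LZ}
Let $a,a^0\in\mathcal A(w)$ and $\xi\in\R^n$. There is a unique $Z\in\R^n$ with $Z'=\xi'$ and $a^0_n(Z)=a_n(\xi)$, and $c|\xi|\le|Z|\le C|\xi|$.
\end{lemma}

\begin{proof}
The function $a_n^0(\xi',\cdot)$ is an increasing bijection of $\R$, which gives $Z$. By \eqref{mon},
$$
c\,w(|Z|)|Z|^2\le a^0(Z)\cdot Z\le C\big(w(|Z|)+w(|\xi|)\big)|\xi||Z|\,.
$$
If $|Z|>|\xi|$, this and \eqref{w} yield $1\le C(|\xi|/|Z|)^{1-\vartheta}$. The lower bound follows by exchanging $a$ and $a^0$.
\end{proof}

\begin{example}\label{ex}
For $\mu\in(0,1)$, $p\in(1,\infty)$, and $A\in\mathcal S$, put
$$
w_\mu(t):=\Big(\frac{\mu^2+t^2}{1+\mu^2t^2}\Big)^{(p-2)/2}\,,\qquad a^\mu_{p,A}(\xi):=w_\mu\big(\sqrt{A\xi\cdot\xi}\big)A\xi\,.
$$
The quotient $tw_\mu'(t)/w_\mu(t)$ lies between $0$ and $p-2$. Thus $\sigma a^\mu_{p,A}\in\mathcal A(\sigma w_\mu)$ for all $\sigma>0$, with $\vartheta$ and $L$ depending only on $p$ and $\Lambda$. Also, $w_\mu(1)=1$, and $a^\mu_{p,A}\to a_{p,A}$ locally uniformly as $\mu\to0$.
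\end{example}

We finally note some properties of \eqref{defZ}. The map $\mathcal Z(A,\bn,\cdot)$ is a positively $1$-homogeneous bijection of $\R^n$. By the implicit function theorem, this map and its inverse are smooth in all arguments away from the origin. By compactness, with constants depending on $n,p,\Lambda$,
\begin{equation}\label{Zlip}
\begin{split}
c|\xi-\zeta|\le|\mathcal Z(A,\bn,\xi)-\mathcal Z(A,\bn,\zeta)|&\le C|\xi-\zeta|\,,\\
|\mathcal Z(A,\bn,\xi)-\mathcal Z(\bar A,\bar\bn,\xi)|&\le C\big(|A-\bar A|+|\bn-\bar\bn|\big)|\xi|\,.
\end{split}
\end{equation}

%%%%%%%%%%%%%%%%
\section{Variational Solutions}\label{S3}
%%%%%%%%%%%%%%%%

Let $B$ be a ball. Suppose that $p$ is constant, or that $B$ is centered on $\Sigma$ and $p=p_\pm$ in $B^\pm$. We set
$$
X(B):=\{\phi\in W^{1,1}(B)\,:\,|\nabla\phi|^p\in L^1(B)\}\,,\qquad X_0(B):=X(B)\cap W_0^{1,1}(B)\,.
$$

\begin{lemma}\label{Lden}
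Lipschitz functions are dense in $X(B)$, and $C_c^\infty(B)$ is dense in $X_0(B)$.
\end{lemma}

\begin{proof}
We may assume that $p_-<p_+$. Write $\phi=\phi^*+(\phi-\phi^*)$. The first term belongs to $W^{1,p_+}(B)$. The second vanishes in $B^+$ and belongs to $W^{1,p_-}(B^-)$, with zero trace on $\Sigma$. If $\phi\in X_0(B)$, they belong to $W_0^{1,p_+}(B)$ and $W_0^{1,p_-}(B^-)$, respectively. It remains to approximate them separately.
\end{proof}

Let $A\in\mathcal S$ and $f$ be measurable and bounded, and let $\sigma=\sigma_\pm>0$ in $B^\pm$. By Lemma~\ref{Lden}, the equation $\dv(\sigma a_{p,A}(\nabla h))=\dv f$ for $h\in X(B)$ can be tested with any function in $X_0(B)$. Given $g\in X(B)$, it therefore has exactly one solution in $g+X_0(B)$, namely the minimizer of the strictly convex functional
\begin{equation}\label{J}
\mathcal J[h]:=\int_B\Big(\frac\sigma p(A\nabla h\cdot\nabla h)^{p/2}-f\cdot\nabla h\Big)\,.
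\end{equation}

We shall use monotonicity in the following form. Let $p$ be constant on a set $E$, let $q\ge\max\{p,2\}$, and let $\fint_E|\nabla u|^p\le N^p$ and $\fint_E|\nabla(u-h)|^p=d^p$. Then
\begin{equation}\label{M}
\fint_E\big(a_{p,A}(\nabla u)-a_{p,A}(\nabla h)\big)\cdot\nabla(u-h)\ge c\,(N+d)^p\Big(\frac d{N+d}\Big)^q
\end{equation}
with $c=c(p,\Lambda)$. Indeed, the integrand is at least $c(|\nabla u|+|\nabla h|)^{p-2}|\nabla(u-h)|^2$. Its mean is at least $c\,d^p$ if $p\ge2$ and, by H\"older's inequality, at least $c\,d^2(N+d)^{p-2}$ if $p<2$.

%%%%%%%%%%%%%%%%
\section{$C^{1,\alpha}$-Estimates for Flat Interfaces}\label{S4}
%%%%%%%%%%%%%%%%

We consider solutions $u\in H^1_{loc}$ to two model problems. The first is the laminate
\begin{equation}\label{L}
\dv a(x_n,\nabla u)=0\,,
\end{equation}
where $a$ is measurable in $x_n$ and $a(x_n,\cdot)\in\mathcal A(w)$ for all $x_n$. In that case we set $w_\pm:=w$. The second is the two-phase problem
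\begin{equation}\label{T}
\sum_\pm\int_{\{\pm x_n>0\}}a_\pm(\nabla u)\cdot\nabla\phi+b\int_\Sigma\phi=0\quad\text{for all test functions }\phi\,,
\end{equation}
where $a_\pm\in\mathcal A(w_\pm)$, the weights $w_\pm$ are unrelated, and $b\in\R$.

Both classes are invariant under the replacement of $u$ by $u(y+\rho x)/(\rho t)$ with $\rho,t>0$, provided that $y\in\Sigma$ for \eqref{T}. They are also invariant under the reflection $R$ and under multiplication of the equation by a positive number.

As the weights are bounded above and below, tangential difference quotients show that $F:=\nabla'u$ belongs to $H^1_{loc}$ and that
\begin{equation}\label{lin}
\dv(\mathsf A\nabla F_k)=0\,,\qquad \mathsf A:=D_\xi a(\cdot,\nabla u)\,.
\end{equation}
The matrix $\mathsf A$ satisfies \eqref{a} with $\mathsf w:=w_\pm(|\nabla u|)$ in place of $w(|\xi|)$. By De Giorgi's theorem, $F$ is continuous, although not yet with universal bounds. We set
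$$
\omega(E):=\sum_k\osc_EF_k\,.
$$

\subsection{The Tangential Gradient and the Flux}\label{S41}

Let $u$ solve \eqref{L}, and fix $a^0\in\mathcal A(w)$ independent of $x_n$. We introduce the flux $G:=a_n(x_n,\nabla u)$ and define $Z$ by
\begin{equation}\label{Z}
Z'=F\,,\qquad a_n^0(Z)=G\,.
\end{equation}
By Lemma~\ref{LZ}, $|Z|$ is comparable to $|\nabla u|$. If $a=a^0$, then $Z=\nabla u$.

\begin{proposition}\label{Pflux}
If $u$ solves \eqref{L} in $B_{2r}$, then $Z\in H^1_{loc}(B_{2r})$ and
\begin{equation}\label{bmo}
\fint_{B_r}|Z-(Z)_{B_r}|\le C\omega(B_{2r})\,.
\end{equation}
\end{proposition}

\begin{proof}
By scaling, it suffices to bound the left-hand side by $C$ when $r=1$ and $\omega(B_2)\le1$. The chain rule along horizontal lines and \eqref{L} give
\begin{equation}\label{dG}
\partial_kG=(\mathsf A\nabla F_k)_n\,,\qquad \partial_nG=-\sum_k(\mathsf A\nabla F_k)_k\,.
\end{equation}
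Thus $G\in H^1_{loc}$ and $|\nabla G|\le C\mathsf w|\nabla F|$. Since $\zeta\mapsto(\zeta',a_n^0(\zeta))$ is a bi-Lipschitz diffeomorphism, we have $Z\in H^1_{loc}$. Differentiating \eqref{Z} and using that $w(|Z|)$ is comparable to $\mathsf w$, we find
\begin{equation}\label{dZ}
|\nabla Z|\le C|\nabla F|\,.
\end{equation}

Let $\bar F_k$ be the point of the interval $\overline{F_k(B_2)}$ closest to zero. Then $|F-\bar F|\le\min\{1,|\nabla u|\}$. For $T\ge1$, put $W:=w(|Z|+T)$. By \eqref{w} and \eqref{dZ}, we have $|\nabla W|\le CT^{-1}W|\nabla F|$. We test \eqref{lin} with $(F_k-\bar F_k)\eta^2/W$, where $\eta\in C_c^\infty(B_2)$ is a cut-off function equal to one in $B_1$. Summing over $k$ gives
$$
\int\frac{\mathsf w}W|\nabla F|^2\eta^2\le C\int\frac{\mathsf w}W|\nabla F||F-\bar F|\,\eta|\nabla\eta|+\frac CT\int\frac{\mathsf w}W|\nabla F|^2\eta^2\,.
$$
We fix a universal $T$ for which the last term can be absorbed. Since $t^2w(t)$ is increasing, we have $\mathsf w|F-\bar F|^2\le Cw(|\nabla u|+1)\le CW$. In addition, $\mathsf w\ge cW$ where $|Z|\ge1$. Young's inequality and \eqref{dZ} now yield
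$$
\int_{B_1\cap\{|Z|\ge1\}}|\nabla Z|^2\le C\,.
$$
We conclude by applying Poincar\'e's inequality to $(1-1/|Z|)_+Z$, which differs from $Z$ by at most one.
\end{proof}

\begin{remark}
For $n=2$, \eqref{dG} turns the weak form of \eqref{lin} into $\int\partial_1\phi\,\partial_2G=\int\partial_2\phi\,\partial_1G$. With $\phi=F$, this is the identity on which \cite{LW21} rests. Here it is used with $\phi=(F-\bar F)\eta^2/W$.
\end{remark}

\subsection{The Oscillation of the Tangential Gradient}\label{S42}

From now on, we set $\varepsilon:=1/(20n)$. The next lemma is proved in Appendix~\ref{App}.

\begin{lemma}\label{LDG}
Let $u$ solve \eqref{L} or \eqref{T} in a neighborhood of $\bar B_1$, with $\omega(B_1)\le1$. Assume that there are numbers $\lambda_\pm>0$ and a function $\Theta\ge1$ such that
\begin{equation}\label{H}
\lambda_\pm\Theta^{-1}\le w_\pm(|\nabla u|+1)\le\lambda_\pm\Theta\quad\text{in }B_1^\pm\,,\qquad\|\Theta\|_{L^{2n}(B_1)}\le C\,.
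\end{equation}
\begin{itemize}
\item[(a)] There is a universal $\nu>0$, independent of $\lambda_\pm$, with the following property. If $v=\pm F_k$, $l\in\R$, and $|\{v>l\}\cap B_{1/2}|\le\nu$, then $v\le l+4\varepsilon$ in $B_{1/4}$.
\item[(b)] If $\tau_0\le\lambda_-/\lambda_+\le1/\tau_0$, then $\omega(B_{1/4})\le1-\delta$, where $\delta>0$ depends only on $\tau_0$ and on $n,\vartheta,L$.
\end{itemize}
\end{lemma}

We also need a standard absorption argument.

\begin{lemma}\label{Labs}
Let $Y\in L^1(B_r)$ be locally bounded in $B_r$, and suppose that
$$
|Y(x)-Y(y)|\le C_0\Big(\frac{|x-y|}\rho\Big)^\alpha\sup_{B_\rho(x)}|Y|
$$
whenever $B_\rho(x)\Subset B_r$, $|x-y|\le\rho/10$, and $x_ny_n>0$. Then
$$
\sup_{B_{3r/4}}|Y|+r^\alpha[Y]_{\alpha;B_{r/2}^\pm}\le C(n,\alpha,C_0)\fint_{B_r}|Y|\,.
$$
\end{lemma}

\begin{proof}
Let $s:=7r/8$ and $Q:=\sup_{B_s}(s-|x|)^n|Y(x)|<\infty$. Take $\rho=(s-|x|)/2$ and $t\le1/10$, and average over the part of $B_{t\rho}(x)$ lying on the same side of $\Sigma$ as $x$. This gives $Q\le Ct^{-n}\int_{B_r}|Y|+Ct^\alpha Q$. Choosing $t$ small bounds the supremum. The seminorm is then bounded by means of the assumption with $\rho=r/4$.
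\end{proof}

\subsection{Estimates for Laminates}\label{S43}

\begin{proposition}\label{PL}
There is a universal $\alpha\in(0,1)$ such that every solution $u\in H^1(B_r)$ to \eqref{L} satisfies
\begin{gather}
\omega(B_s)\le C(s/r)^\alpha\omega(B_r)\quad(0<s\le r)\,,\qquad r^\alpha[Z]_{\alpha;B_{r/2}}\le C\omega(B_r)\,,\label{L1}\\
\sup_{B_{r/2}}|\nabla u|+r^\alpha[Z]_{\alpha;B_{r/2}}\le C\fint_{B_r}|\nabla u|\,.\label{L2}
\end{gather}
\end{proposition}

\begin{proof}
Assume first that $r=4$ and $\omega(B_4)=1$. By \eqref{bmo}, the mean oscillation of $Z$ over any ball contained in $B_2$ is at most $C$. The John-Nirenberg inequality then bounds $Z-(Z)_{B_1}$ in $L^{2nL}(B_1)$. By \eqref{w1} and Lemma~\ref{LZ}, condition \eqref{H} holds with
$$
\lambda_+=\lambda_-=w(|(Z)_{B_1}|+1)\,,\qquad\Theta=C(1+|Z-(Z)_{B_1}|)^L\,.
$$
Hence $\omega(B_{1/4})\le(1-\delta)\omega(B_4)$ by Lemma~\ref{LDG}~(b). Scaling and iterating, we obtain the first estimate in \eqref{L1}, for any center. The second follows from it, \eqref{bmo}, and Campanato's characterization of H\"older spaces. Since $\omega(E)\le2n\sup_E|Z|$, Lemma~\ref{Labs} applies to the continuous function $Z$ and gives \eqref{L2}.
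\end{proof}

\subsection{Estimates for Two Phases}\label{S44}

\begin{proposition}\label{PT}
There is a universal $\alpha\in(0,1)$ such that every solution $u\in H^1(B_r)$ to \eqref{T} satisfies
\begin{equation}\label{Test}
\sup_{B_{r/2}}|\nabla u-\zeta|+r^\alpha[\nabla u]_{\alpha;B_{r/2}^\pm}\le C\fint_{B_r}|\nabla u-\zeta|
\end{equation}
whenever $\zeta$ takes constant values $\zeta_\pm$ in $B_r^\pm$ with $\zeta_+'=\zeta_-'$.
\end{proposition}

In a ball which does not meet $\Sigma$, we may apply \eqref{L1} with $Z=\nabla u$. Thus
\begin{equation}\label{int}
s^\alpha[\nabla u]_{\alpha;B_{s/2}(x)}\le C\omega(B_s(x))\,,\qquad 0<s\le|x_n|\,.
\end{equation}
We first reduce Proposition~\ref{PT} to the decay of $\omega$ on $\Sigma$.

\begin{lemma}\label{Lred}
Let $u\in H^1(B_r)$ solve \eqref{T}, and assume that, for some $\theta_0,\delta_0\in(0,1)$,
\begin{equation}\label{dec}
\omega(B_{\theta_0\rho}(y))\le(1-\delta_0)\,\omega(B_\rho(y))\quad\text{whenever }y\in\Sigma\,,\ B_\rho(y)\Subset B_r\,.
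\end{equation}
Then \eqref{Test} holds, with $\alpha$ and $C$ depending also on $\theta_0$ and $\delta_0$.
\end{lemma}

\begin{proof}
We claim that, after decreasing $\alpha$,
\begin{equation}\label{dec2}
\omega(B_s(x))\le C(s/\rho)^\alpha\omega(B_\rho(x))\,,\qquad s\le\rho/4\,,\quad B_\rho(x)\Subset B_r\,.
\end{equation}
If $|x_n|\ge\rho/4$, this is \eqref{L1}. If $|x_n|\le s$, it follows by iterating \eqref{dec} at $\bar x:=(x',0)$, since $B_s(x)\subset B_{2s}(\bar x)\subset B_{\rho/2}(\bar x)\subset B_\rho(x)$. If $s<|x_n|<\rho/4$, we combine the two arguments at the intermediate radius $|x_n|$. The bound \eqref{dec2} is trivial for $\rho/4<s\le\rho$.

Now let $x_n,y_n>0$ and $d:=|x-y|\le\rho/10$. Put $x^j:=x+2^{1-j}de_n$ and $y^j:=y+2^{1-j}de_n$ for $j\ge0$. By \eqref{int} and \eqref{dec2},
$$
|\nabla u(x^j)-\nabla u(x^{j+1})|\le C\omega(B_{2^{2-j}d}(x))\le C(2^{-j}d/\rho)^\alpha\omega(B_\rho(x))\,.
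$$
The final bound also holds for the pair $(y^j,y^{j+1})$ and, with $j=0$, for $(x^0,y^0)$. Summing gives $|\nabla u(x)-\nabla u(y)|\le C(d/\rho)^\alpha\omega(B_\rho(x))$, and the lower side is treated alike. In particular, $\nabla u$ is locally bounded in $B_r$. As $\zeta_+'=\zeta_-'$, we have $\omega(E)\le2n\sup_E|\nabla u-\zeta|$, and Lemma~\ref{Labs} applies to $\nabla u-\zeta$.
\end{proof}

The other ingredient is Krylov's boundary estimate, in the following form.

\begin{lemma}\label{LK}
Let $z\in C^2(B_1^-)\cap C(\overline{B_1^-})$ solve $\operatorname{tr}(\mathsf M D^2z)=0$, where $\mathsf M$ is symmetric, locally Lipschitz in $B_1^-$, and has eigenvalues in $[1/L,L]$. If $|z|\le1$ in $B_1^-$ and $|z|\le e\le1$ on $\Sigma\cap B_1$, then there is $s\in\R$ such that
$$
|z(x)-sx_n|\le C|x|^{1+\alpha_1}+e\quad\text{in }B_{1/2}^-\,,
$$
with a universal $\alpha_1>0$.
\end{lemma}

\begin{proof}
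For $e=0$, this is \cite[Theorem~9.31]{GT01}, combined with the usual barrier bound $|z|\le C|x_n|$ in $B_{1/2}^-$. In general, we solve the same linear equation with boundary values $\operatorname{sign}(z)(|z|-e)_+$, see \cite[Theorem~6.13]{GT01}. The solution vanishes on $\Sigma$ and differs from $z$ by at most $e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PT}]
We have to verify \eqref{dec} with universal constants. By scaling, we may assume that $u$ solves \eqref{T} in $B_4$ and that $\omega(B_4)=1$.

\smallskip
\noindent\textit{Step~1: Bounded Contrast.} For $\rho\in(0,1]$, put $u_\rho(x):=u(\rho x)/\rho$ and $\xi_\pm(\rho):=\nabla u_\rho(\pm e_n)$. Join $x\in B_1^\pm$ vertically to $(x',\pm1)$ and then horizontally to $\pm e_n$. Applying \eqref{int} along this path yields
\begin{equation}\label{log}
|\nabla u_\rho(x)-\xi_\pm(\rho)|\le C\log(2/|x_n|)\,,\qquad x\in B_1^\pm\,.
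\end{equation}
By \eqref{w1}, each $u_\rho$ satisfies \eqref{H} with
$$
\lambda_\pm(\rho):=w_\pm(|\xi_\pm(\rho)|+1)\,,\qquad\Theta:=C\log^{L+1}(2/|x_n|)\,.
$$
After a reflection and a multiplication of the equation, we may assume that $\lambda_+(1)=1$ and $\tau:=\lambda_-(1)\le1$. Lemma~\ref{LDG}~(b) gives the desired decay if $\tau\ge\tau_0$, for a universal $\tau_0$ to be chosen below.

This already proves the proposition in the \emph{symmetric case}, in which $w_-=w_+$, $a_-=R\circ a_+\circ R$, and $u$ is even in $x_n$. Indeed, $\tau=1$ for every ball centered on $\Sigma$ in that case.

\smallskip
\noindent\textit{Step~2: The Stiff Side.} Let $\tau<\tau_0$. We write $\xi_\pm:=\xi_\pm(1)$ and $b':=b+a_-(\xi_-)\cdot e_n$. Let $\mathcal V$ be the space of functions in $H^1(B_1^+)$ which vanish on the spherical part of the boundary. Since $a_+$ is Lipschitz and strongly monotone, there is $h\in u+\mathcal V$ such that
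$$
\int_{B_1^+}a_+(\nabla h)\cdot\nabla\phi+b'\int_{\Sigma\cap B_1}\phi=0\,,\qquad\phi\in\mathcal V\,.
$$
Take $\phi=u-h$, test \eqref{T} with $\phi^*$, and subtract. We get
$$
\int_{B_1^+}\big(a_+(\nabla u)-a_+(\nabla h)\big)\cdot\nabla\phi=-\int_{B_1^-}\big(a_-(\nabla u)-a_-(\xi_-)\big)\cdot\nabla\phi^*\,.
$$
With $t:=|\nabla\phi|$, it follows from \eqref{mon}, \eqref{w2}, \eqref{H}, and \eqref{log} that
$$
\int_{B_1^+}\Theta^{-1}\,t\min\{t^{L+1},t^{1-\vartheta}\}\le C_1\tau\int_{B_1^+}\Theta t\,.
$$
The integrand on the left is at least $2C_1\tau\Theta t$ wherever
$$
t\ge t_0:=\max\big\{(2C_1\tau\Theta^2)^{1/(L+1)},\,(2C_1\tau\Theta^2)^{1/(1-\vartheta)}\big\}\,.
$$
So the set $\{t\ge t_0\}$ carries at most half of the finite integral $\int\Theta t$. Since all powers of $\Theta$ are integrable,
$$
\int_{B_1^+}|\nabla(u-h)|\le2\int_{B_1^+}\Theta t_0\le C\tau^{1/(L+1)}\,.
$$
The function $h^*$ solves a symmetric problem \eqref{T}, with $2b'$ in place of $b$. We apply \eqref{Test} to it with $\zeta_+=\xi_+$ and $\zeta_-=R\xi_+$, and obtain $[\nabla h]_{\alpha;B_{1/2}^+}\le C$. With $\xi:=\nabla h(0)$, we conclude that
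\begin{equation}\label{eta}
\int_{B_1^+}|\nabla u_\rho-\xi|\le\eta:=C\rho^\alpha+C\rho^{-n}\tau_0^{1/(L+1)}\,,\qquad\rho\le1/2\,.
\end{equation}
We shall choose $\rho$ and $\tau_0$ such that $\eta\le1$. Then \eqref{log} and \eqref{eta} give $|\xi-\xi_+(\rho)|\le C$ and $\|\nabla u_\rho-\xi\|_{L^{4n-1}(B_1^+)}\le C$. By the Cauchy-Schwarz inequality, $\|\nabla u_\rho-\xi\|_{L^{2n}(B_1^+)}\le C\eta^{1/4n}$. Morrey's inequality yields
\begin{equation}\label{plus}
|u_\rho(x)-u_\rho(0)-\xi\cdot x|\le C\eta^{1/4n}\quad\text{in }\overline{B_1^+}\,.
\end{equation}

\smallskip
\noindent\textit{Step~3: The Soft Side.} In $B_1^-$, consider
$$
z(x):=u_\rho(x)-u_\rho(0)-\xi'\cdot x'-(\xi_-(\rho)\cdot e_n)x_n\,.
$$
We have $|\nabla'u_\rho-\xi'|\le C$ because of \eqref{eta} and $\omega(B_4)=1$. Together with \eqref{log}, this shows that $z$ is continuous on $\overline{B_1^-}$ and that $|z|\le C$. By \eqref{plus}, $|z|\le C\eta^{1/4n}$ on $\Sigma$. The function $u_\rho$ is smooth in $B_1^-$ by \eqref{int} and Schauder theory. Thus Lemma~\ref{LK} applies to $z/C$, with $\mathsf M$ the symmetric part of $Da_-(\nabla u_\rho)/w_-(|\nabla u_\rho|)$.

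We combine its conclusion with \eqref{plus} and rescale by $\theta\in(0,1/2)$. There are affine functions $\ell_\pm$ with $\nabla'\ell_\pm=\xi'$ such that
\begin{equation}\label{flat}
|u_{\theta\rho}-\ell_\pm|\le e:=C\theta^{\alpha_1}+C\theta^{-1}\eta^{1/4n}\quad\text{in }B_1^\pm\,.
\end{equation}

\smallskip
\noindent\textit{Step~4: Conclusion.} Choose a universal $s\in(0,1/2)$ with $|B_{1/2}\cap\{|x_n|<s\}|\le\nu$. For $x\in B_{1/2}$ with $|x_n|\ge s$ and $0<t<s/2$, compare $\partial_ku_{\theta\rho}(x)$ with the difference quotient of step $t$. By \eqref{int} and \eqref{flat},
$$
|\partial_ku_{\theta\rho}(x)-\xi_k|\le C(t/s)^\alpha+2e/t\,.
$$
We now choose $t$, $\theta$, $\rho$, and $\tau_0$, in this order, so that the right-hand side is at most $\varepsilon$. All these numbers are universal. Lemma~\ref{LDG}~(a), applied to $\pm\partial_ku_{\theta\rho}$ with $l=\pm\xi_k+\varepsilon$, gives $|\partial_ku_{\theta\rho}-\xi_k|\le5\varepsilon$ in $B_{1/4}$. Therefore $\omega(B_{\theta\rho/4})\le10n\varepsilon=1/2$, and \eqref{dec} is proved.
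\end{proof}

\subsection{Removing the Regularization}\label{S45}

\begin{proof}[Proof of Theorem~\ref{T3}]
In case (a), put $\sigma=1$ and $f=0$. In case (b), $\dv f$ is a constant multiple of the surface measure on $\Sigma$. Let $\mathcal J_\mu$ be obtained from \eqref{J} by replacing $t^p/p$ with $\int_0^tsw_\mu(s)\,\mathrm ds$, where $t=\sqrt{A\nabla h\cdot\nabla h}$. By Example~\ref{ex}, its Euler-Lagrange equation has the form \eqref{L} in case (a) and \eqref{T} in case (b). The parameters $\vartheta$ and $L$ depend only on the exponents and on $\Lambda$.

By Lemma~\ref{Lden}, there are Lipschitz functions $g_i\to h$ in $X(B_r)$ and numbers $\mu_i\to0$ with $\mathcal J_{\mu_i}[g_i]\to\mathcal J[h]$. Let $h_i$ minimize $\mathcal J_{\mu_i}$ on $g_i+H_0^1(B_r)$. Since $w_\mu(s)\ge s^{-\vartheta}$ for $s\ge1$, the sequence $(h_i)$ is bounded in $W^{1,2-\vartheta}(B_r)$. A subsequence converges weakly to some $\tilde h\in h+W_0^{1,1}(B_r)$.

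We claim that, along a further subsequence, $\nabla h_i$ converges almost everywhere. In case (b), this follows from \eqref{L2} in balls not meeting $\Sigma$. In case (a), define $Z_i$ by \eqref{Z} with $a^0=a^{\mu_i}_{p,I}$. By \eqref{L2}, $(\nabla h_i)$ is locally bounded and $Z_i$ converges locally uniformly to some $Z$. For almost every $x$, each cluster point $\xi$ of $(\nabla h_i(x))$ satisfies $\mathcal Z(A(x_n),e_n,\xi)=Z(x)$. This determines $\xi$ and proves the claim.

As $2-\vartheta>1$, it follows that $\nabla h_i\to\nabla\tilde h$ in $L^1(B_r)$. By Fatou's lemma, $\mathcal J[\tilde h]\le\liminf\mathcal J_{\mu_i}[h_i]\le\mathcal J[h]$. Hence $\tilde h\in h+X_0(B_r)$, and $\tilde h=h$ by uniqueness of the minimizer. It remains to pass to the limit in \eqref{L2}, and in \eqref{Test} with $\zeta=0$.
\end{proof}

%%%%%%%%%%%%%%%%
\section{$C^{1,\gamma}$-Regularity for Curved Interfaces}\label{S5}
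%%%%%%%%%%%%%%%%

In this section, $C$ and the small radius $r_0$ depend on the data listed in the theorem under consideration. All exponents are independent of $K$ and $m$. We set $q:=\max\{2,p_0,\dots,p_m\}$ and $\|Y\|_{p,E}:=(\fint_E|Y|^p)^{1/p}$.

\subsection{Touching Interfaces}

We work under the assumptions of Theorem~\ref{T2} and put $\beta':=\beta/(1+\beta)$. For $i<j$, the function $\psi=\varphi_j-\varphi_i$ is non-negative. Taylor's formula gives $0\le\psi-t|\nabla\psi|+Ct^{1+\beta}$ for all $t>0$, whence $|\nabla\psi|\le C\psi^{\beta'}$. Consequently, $S(x',\varphi_j(x')):=\nabla\varphi_j(x')$ defines a bounded $C^{\beta'}$-function on the union of the graphs. We extend it to $\R^n$ with the same properties and set
$$
\bn:=\frac{(-S,1)}{\sqrt{1+|S|^2}}\,,\qquad Z:=\mathcal Z(A,\bn,\nabla u)\,,\qquad N(y,r):=1+\|\nabla u\|_{p,B_r(y)}\,.
$$

\begin{lemma}\label{LC1}
There is $\beta_1\in(0,\beta']$ with the following property. For $y\in B_{3/4}$ and $r\le r_0$, there is a vector field $Y$ on $B:=B_r(y)$ such that
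\begin{equation}\label{comp}
\|Z-Y\|_{p,B}\le Cr^{\beta_1}N(y,2r)\,,\qquad\sup_{B_{r/2}(y)}|Y|+r^\alpha[Y]_{\alpha;B_{r/2}(y)}\le CN(y,2r)\,.
\end{equation}
\end{lemma}

\begin{proof}
Write $N:=N(y,2r)$ and $\bar\varphi_j(x'):=\varphi_j(y')+S(y)\cdot(x'-y')$. The graphs of the $\bar\varphi_j$ are ordered hyperplanes orthogonal to $\bn(y)$. Let $\bar A:=A_j(y)$ in the $j$-th layer which they define.

If $|\varphi_j(y')-y_n|>Cr$ with $C$ large, then $B$ lies on the same side of the graphs of $\varphi_j$ and $\bar\varphi_j$. Otherwise, $|\nabla\varphi_j-S(y)|\le Cr^{\beta'}$ and $|\varphi_j-\bar\varphi_j|\le Cr^{1+\beta'}$ for $|x'-y'|\le r$. It follows that $\fint_B|A-\bar A|\le Cr^{\beta'}$.

By the higher integrability theorem \cite[Chapter~6]{Gi03}, we have $\|\nabla u\|_{s,B}\le CN$ for some $s=s(n,p,\Lambda)>p$. Since $A-\bar A$ is bounded, H\"older's inequality gives
\begin{equation}\label{err}
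\big\||A-\bar A|\,|\nabla u|\big\|_{p,B}\le Cr^{\beta_2}N\,,\qquad\|E\|_{p/(p-1),B}\le Cr^{\beta_2}N^{p-1}
\end{equation}
for some $\beta_2\in(0,\beta']$, where $E:=a_{p,\bar A}(\nabla u)-a_{p,A}(\nabla u)+f-f(y)$.

Let $h\in u+W_0^{1,p}(B)$ solve $\dv a_{p,\bar A}(\nabla h)=0$, and let $d:=\|\nabla(u-h)\|_{p,B}$. We test $\dv(a_{p,\bar A}(\nabla u)-a_{p,\bar A}(\nabla h))=\dv E$ with $u-h$. By \eqref{M} and \eqref{err}, we obtain $(d/(N+d))^q\le Cr^{\beta_2}$. Thus $d\le Cr^{\beta_1}N$ with $\beta_1:=\beta_2/q$, provided that $r_0$ is small.

Put $Y:=\mathcal Z(\bar A,\bn(y),\nabla h)$. The first bound in \eqref{comp} follows from \eqref{Zlip}, \eqref{err}, and the bound on $d$. The second is Theorem~\ref{T3}~(a) after a rotation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Since $|Z|$ is comparable to $|\nabla u|$, we infer from \eqref{comp} that, for $\rho\le r/2$,
\begin{align}
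N(y,\rho)&\le C_2\big(1+(r/\rho)^nr^{\beta_1}\big)N(y,2r)\,,\label{i1}\\
\fint_{B_\rho(y)}|Z-(Z)_{B_\rho(y)}|&\le C\big((\rho/r)^\alpha+(r/\rho)^nr^{\beta_1}\big)N(y,2r)\,.\label{i2}
\end{align}
Set $\varsigma:=\beta_1/(n+\alpha)$ and $\epsilon_1:=\alpha\varsigma/2$, and choose $\theta\le1/4$ with $2C_2\le\theta^{-\epsilon_1}$. By \eqref{i1}, $N(y,\theta s)\le\theta^{-\epsilon_1}N(y,s)$ for all sufficiently small $s$. We iterate and use the trivial bound $N(y,\rho)\le(s/\rho)^nN(y,s)$ for the remaining radii. This gives
\begin{equation}\label{growth}
N(y,\rho)\le C(s/\rho)^{\epsilon_1}N(y,s)\,,\qquad\rho\le s\le2r_0\,.
\end{equation}
In particular, $N(y,2r)\le Cr^{-\epsilon_1}N_0$. For $\rho=r^{1+\varsigma}$, the right-hand side of \eqref{i2} is therefore at most $C\rho^\gamma N_0$, where $\gamma:=\epsilon_1/(1+\varsigma)\le\beta'$. By Campanato's theorem, $\|Z\|_{C^\gamma(B_{1/2})}\le CN_0$. Hence $|\nabla u|\le CN_0$ in $B_{1/2}$. For $x,y\in\Omega_j\cap B_{1/2}$, we finally deduce from \eqref{Zlip} that
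\[
|\nabla u(x)-\nabla u(y)|\le C|Z(x)-Z(y)|+C|x-y|^{\beta'}N_0\le C|x-y|^\gamma N_0\,.\qedhere
\]
\end{proof}

\subsection{A Jumping Exponent}

We turn to Theorem~\ref{T1}. The map $x\mapsto(x',x_n-\varphi_1(x'))$ is a $C^{1,\beta}$-diffeomorphism whose Jacobian matrix $J$ has determinant one. It transforms \eqref{eq} into an equation of the same form, with $JAJ^T$ and $Jf$ in place of $A$ and $f$. If we first rotate so that the interface is horizontal at a given point and restrict to a small neighborhood, the new matrices have eigenvalues in $[1/(2\Lambda),2\Lambda]$.

The assertion being local, we may thus assume that the interface is $\Sigma$. We write $p_\pm$, $A_\pm$, $f_\pm$ for the data on the two sides and assume, after a reflection, that $p_-\le p_+$. For $y\in\Sigma$, we put
$$
N(y,r):=1+\|\nabla u\|_{p_+,B_r^+(y)}+\|\nabla u\|_{p_-,B_r^-(y)}\,.
$$

\begin{lemma}\label{LC2}
For $y\in\Sigma\cap B_{3/4}$ and $r\le r_0$, there is $h\in X(B)$, $B:=B_r(y)$, such that
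$$
\|\nabla(u-h)\|_{p_\pm,B^\pm}\le Cr^{\beta/q^2}N(y,r)\,,\qquad\sup_{B_{r/2}(y)}|\nabla h|+r^\alpha[\nabla h]_{\alpha;B^\pm_{r/2}(y)}\le CN(y,r)\,.
$$
\end{lemma}

\begin{proof}
Let $\bar A:=A_\pm(y)$ and $\bar f:=f_\pm(y)$ in $B^\pm$, and let $h\in u+X_0(B)$ solve $\dv a_{p,\bar A}(\nabla h)=\dv\bar f$. Then
\begin{equation}\label{diff}
\dv\big(a_{p,\bar A}(\nabla u)-a_{p,\bar A}(\nabla h)\big)=\dv E\,,\qquad|E|\le Cr^\beta(1+|\nabla u|)^{p-1}\,.
\end{equation}
We write $N:=N(y,r)$, $\phi:=u-h$, and
$$
d_\pm:=\|\nabla\phi\|_{p_\pm,B^\pm}\,,\qquad M_\pm:=(N+d_\pm)^{p_\pm}\Big(\frac{d_\pm}{N+d_\pm}\Big)^q\,.
$$
Distinguishing between $d_\pm\le N$ and $d_\pm>N$, we see that $N^{p_\pm-1}d_\pm\le N^{p_\pm}+2^qM_\pm$. Testing \eqref{diff} with $\phi$ and using \eqref{M}, we get
$$
M_++M_-\le Cr^\beta\sum_\pm N^{p_\pm-1}d_\pm\le Cr^\beta\big(N^{p_+}+M_++M_-\big)\,,
$$
since $N\ge1$ and $p_-\le p_+$. For small $r_0$, it follows that $M_+\le Cr^\beta N^{p_+}$, and so $d_+\le Cr^{\beta/q}N$.

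Next, $\|\nabla\phi^*\|_{p_-,B^-}\le d_+$ by H\"older's inequality. The function $\phi-\phi^*$ belongs to $X_0(B)$ and vanishes in $B^+$. Testing \eqref{diff} with it gives
$$
M_-\le C(N+d_-)^{p_--1}d_++Cr^\beta N^{p_--1}(d_-+d_+)\le Cr^{\beta/q}(N+d_-)^{p_-}\,.
$$
Thus $d_-\le Cr^{\beta/q^2}N$ for small $r_0$. In particular, $\fint_B|\nabla h|\le CN$, and Theorem~\ref{T3}~(b) provides the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
If $B_{2r}(y)$ does not meet $\Sigma$, we define $N(y,2r)$ as in Lemma~\ref{LC1}. In the proof of that lemma, $\bar A$ is then constant, and \eqref{comp} holds with $\nabla u$ and $\nabla h$ in place of $Z$ and $Y$. We decrease $\alpha$ and $\beta_1$ so that they serve on both sides and in Lemma~\ref{LC2}, and we define $\varsigma$, $\epsilon_1$, and $\gamma$ as before.

The proof of \eqref{growth} applies to balls centered on $\Sigma$, as well as to balls not meeting $\Sigma$. These two families are linked by $N(y,|y_n|)\le CN(\bar y,2|y_n|)$, where $\bar y:=(y',0)$. Hence $N(y,r)\le Cr^{-\epsilon_1}N_0$ for all small balls of either family with center in $B_{3/4}$.

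Now let $y\in B^\pm_{3/4}$, let $r$ be small, and put $\rho:=r^{1+\varsigma}$ and $D:=B_\rho(y)\cap\{\pm x_n>0\}$. Then $|D|\ge|B_\rho|/2$. If $|y_n|\ge2r$, we use the comparison function in $B_r(y)$. Otherwise, $D\subset B_{3r}^\pm(\bar y)$, and we use the one given by Lemma~\ref{LC2} in $B_{6r}(\bar y)$. In both cases,
$$
\fint_D|\nabla u-(\nabla u)_D|\le C\big((\rho/r)^\alpha+(r/\rho)^nr^{\beta_1}\big)r^{-\epsilon_1}N_0\le C\rho^\gamma N_0\,.
$$
Campanato's theorem on each side of $\Sigma$ yields \eqref{main}.
\end{proof}

%%%%%%%%%%%%%%%%
\appendix
\section{Proof of Lemma~\ref{LDG}}\label{App}
%%%%%%%%%%%%%%%%

We keep the assumptions of Lemma~\ref{LDG}, and let $v=\pm F_k$ and $M:=\sup_{B_1}v$. An interval $[l,l+d]$ is called \emph{admissible} if either
\begin{itemize}
\item[(i)] $d=\varepsilon$, $l\ge M-1$, and the interval does not meet $(-\varepsilon,\varepsilon)$, or
\item[(ii)] $\varepsilon\le l<M$ and $d=(M-l)/2$.
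\end{itemize}

\begin{lemma}\label{LA1}
If $[l,l+d]$ is admissible, $l\le s<t\le l+d$, and $0<\rho<r\le1$, then
\begin{equation}\label{cac}
\sum_\pm\lambda_\pm\int_{B_\rho^\pm\cap\{s<v<t\}}\frac{|\nabla v|^2}\Theta\le\frac{Cd^2}{(r-\rho)^2}\sum_\pm\lambda_\pm|B_r^\pm\cap\{v>s\}|^{1-\frac1{2n}}\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $Q:=\max_\pm(\sup w_\pm/\inf w_\pm)$. Define the Lipschitz function $\psi$ by $\psi=0$ on $(-\infty,s]$ and
$$
\psi'(z):=\min\{Q,(1+1/|z|)^\vartheta\}\ge1\,,\qquad z>s\,.
$$
In both cases (i) and (ii), we have $\psi(v)\le Cd$ in $B_1$; in case (i), this uses $\vartheta<1$. Testing \eqref{lin} with $\psi(v)\eta^2$, where $\eta$ is a cut-off function between $B_\rho$ and $B_r$, gives
$$
\int_{\{v>s\}}\mathsf w\,\psi'(v)|\nabla v|^2\eta^2\le Cd^2\int_{\{v>s\}}\frac{\mathsf w}{\psi'(v)}|\nabla\eta|^2\,.
$$
Since $|v|\le|\nabla u|$, it follows from \eqref{w} that $\mathsf w/\psi'(v)\le w_\pm(|\nabla u|+1)\le\lambda_\pm\Theta$. On $\{s<v<t\}$, we have $|\nabla u|\ge\varepsilon$, so that $\mathsf w\ge c\lambda_\pm\Theta^{-1}$. H\"older's inequality and \eqref{H} complete the proof.
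\end{proof}

\begin{lemma}\label{LA2}
There is a universal $\nu\in(0,|B_{1/2}|)$ such that, if $[l,l+d]$ is admissible and $|\{v>l\}\cap B_{1/2}|\le\nu$, then $v\le l+d$ in $B_{1/4}$.
\end{lemma}

\begin{proof}
By symmetry and homogeneity, we may assume that $\lambda_+=1$ and $\lambda_-=\tau\le1$. Put
$$
\kappa:=\frac{4n}{2n+1}\,,\qquad\chi:=\frac{2n-1}{2n-3}>1\,,\qquad\Phi_\pm(s,r):=|B_r^\pm\cap\{v>s\}|^{1-\frac3{2n}}\,.
$$
Let $l\le s<t\le l+d$, $1/4\le\rho<r\le1/2$, and $g:=\min\{(v-s)_+,t-s\}$. As $\kappa/(2-\kappa)=2n$, H\"older's inequality gives $\|\nabla g\|^2_{L^\kappa(B_\rho^\pm)}\le C\int_{B_\rho^\pm}\Theta^{-1}|\nabla g|^2$. The Sobolev conjugate of $\kappa$ satisfies $2/\kappa^*=1-3/(2n)$. The embedding of $W^{1,\kappa}$ in $L^{\kappa^*}$ on each half-ball therefore yields
$$
(t-s)^2\Phi_\pm(t,\rho)\le C\int_{B_\rho^\pm}\Theta^{-1}|\nabla g|^2+Cd^2\Phi_\pm(s,r)^\chi\,.
$$
Combined with \eqref{cac}, this gives
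\begin{equation}\label{rec}
\Phi_+(t,\rho)+\tau\Phi_-(t,\rho)\le\frac{Cd^2}{(t-s)^2(r-\rho)^2}\big(\Phi_+(s,r)^\chi+\tau\Phi_-(s,r)^\chi\big)\,.
\end{equation}
All values of $\Phi_\pm$ occurring here are at most $y:=\nu^{1-3/(2n)}$. We recall that a non-negative sequence with $x_{j+1}\le C16^jx_j^\chi$ tends to zero if its first term is small in terms of $C$ and $\chi$, see \cite[Lemma~7.1]{Gi03}. We use this fact twice.

First, let $x_j:=\Phi_+\big(l+\frac d2(1-2^{-j}),\frac38+2^{-j-3}\big)$. By \eqref{rec},
$$
x_{j+1}\le C16^j(x_j^\chi+\tau y^\chi)\,,\qquad x_0\le y\,.
$$
Suppose that $x_j^\chi>\tau y^\chi$ for all $j$. Then $x_{j+1}\le2C16^jx_j^\chi$, so that $x_j\to0$ if $\nu$ is universally small. This is a contradiction. By monotonicity of $\Phi_+$, we conclude that
\begin{equation}\label{stage}
\Phi_+(l+d/2,3/8)^\chi\le\tau y^\chi\,.
\end{equation}

Second, let $z_j$ be the value of $\tau^{-1}\Phi_++\Phi_-$ at $\big(l+d-2^{-j-1}d,\frac14+2^{-j-3}\big)$. From \eqref{rec} and \eqref{stage}, we get $z_1\le Cy^\chi$. Since $\tau\le1$, \eqref{rec} also gives $z_{j+1}\le C16^jz_j^\chi$. Hence $z_j\to0$ if $\nu$ is universally small, which is the assertion.
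\end{proof}

\begin{proof}[Proof of Lemma~\ref{LDG}]
(a) Since $\nu<|B_{1/2}|$ and $\omega(B_1)\le1$, we have $l\ge M-1$. If $l\notin(-2\varepsilon,\varepsilon)$, we apply Lemma~\ref{LA2} to $[l,l+\varepsilon]$. Otherwise, we apply it to $[\varepsilon,2\varepsilon]$ and note that $2\varepsilon\le l+4\varepsilon$.

(b) We may assume that $\omega(B_1)\ge1/2$, and we choose $k$ with $\osc_{B_1}F_k\ge10\varepsilon$. We choose the sign in $v=\pm F_k$ so that $M\ge5\varepsilon$. It suffices to decrease the oscillation of $v$ by a fixed amount.

If $|\{v<M-\varepsilon\}\cap B_{1/2}|\le\nu$, then (a) applied to $-v$ gives $v\ge M-5\varepsilon$ in $B_{1/4}$. The oscillation thus drops by at least $5\varepsilon$.

Otherwise, put $l_j:=M-2^{-j}\varepsilon$ and $S_j:=\{l_j<v<l_{j+1}\}\cap B_{1/2}$. Each interval $[l_j,l_{j+1}]$ is admissible of type (ii). The function $\min\{(v-l_j)_+,l_{j+1}-l_j\}$ vanishes on a subset of $B_{1/2}$ of measure at least $\nu$. We use Poincar\'e's inequality, \eqref{H}, and \eqref{cac} with $\rho=1/2$ and $r=1$, and find
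\begin{align*}
2^{-j}|\{v>l_{j+1}\}\cap B_{1/2}|&\le C\int_{S_j}|\nabla v|\le C\Big(\int_{S_j}\Theta\Big)^{1/2}\Big(\int_{S_j}\frac{|\nabla v|^2}\Theta\Big)^{1/2}\\
&\le C\tau_0^{-1/2}\,2^{-j}|S_j|^{1/4}\,.
\end{align*}
The sets $S_j$ are disjoint, so for each $J\ge1$ there is $j<J$ with $|S_j|\le|B_{1/2}|/J$. Hence $|\{v>l_J\}\cap B_{1/2}|\le\nu$ for some $J$ depending only on $\tau_0$ and on $n,\vartheta,L$. Lemma~\ref{LA2} then gives $v\le M-2^{-J-1}\varepsilon$ in $B_{1/4}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF94} E.~Acerbi and N.~Fusco, \emph{A transmission problem in the calculus of variations}, Calc. Var. Partial Differential Equations, 2 (1994), pp.~1--16.

\bibitem{BPU24} V.~Bianca, E.~A. Pimentel, and J.~M. Urbano, \emph{BMO-regularity for a degenerate transmission problem}, Anal. Math. Phys., 14 (2024).

\bibitem{BK16} S.-S. Byun and Y.~Kim, \emph{Elliptic equations with measurable nonlinearities in nonsmooth domains}, Adv. Math., 288 (2016), pp.~152--200.

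\bibitem{CSS21} L.~A. Caffarelli, M.~Soria-Carro, and P.~R. Stinga, \emph{Regularity for $C^{1,\alpha}$ interface transmission problems}, Arch. Ration. Mech. Anal., 240 (2021), pp.~265--294.

\bibitem{CKV86} M.~Chipot, D.~Kinderlehrer, and G.~Vergara-Caffarelli, \emph{Smoothness of linear laminates}, Arch. Rational Mech. Anal., 96 (1986), pp.~81--96.

\bibitem{DB83} E.~DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal., 7 (1983), pp.~827--850.

\bibitem{Do12} H.~Dong, \emph{Gradient estimates for parabolic and elliptic systems from linear laminates}, Arch. Ration. Mech. Anal., 205 (2012), pp.~119--149.

\bibitem{DYZ23} H.~Dong, Z.~Yang, and H.~Zhu, \emph{The insulated conductivity problem with $p$-Laplacian}, Arch. Ration. Mech. Anal., 247 (2023).

\bibitem{Er26} I.~U. Erneta, \emph{Regularity theory for fully nonlinear oblique transmission problems}, arXiv:2606.14858 (2026).

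\bibitem{GT01} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, Berlin, 2001.

\bibitem{Gi03} E.~Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{GN12} Y.~Gorb and A.~Novikov, \emph{Blow-up of solutions to a $p$-Laplace equation}, Multiscale Model. Simul., 10 (2012), pp.~727--743.

\bibitem{Ki18} Y.~Kim, \emph{Gradient estimates for elliptic equations with measurable nonlinearities}, J. Math. Pures Appl., 114 (2018), pp.~118--145.

\bibitem{LW21} Ph.~Lauren\c cot and Ch.~Walker, \emph{$H^2$-regularity for a two-dimensional transmission problem with geometric constraint}, arXiv preprint, March 2021.

\bibitem{LN03} Y.~Y. Li and L.~Nirenberg, \emph{Estimates for elliptic systems from composite material}, Comm. Pure Appl. Math., 56 (2003), pp.~892--925.

\bibitem{LV00} Y.~Y. Li and M.~Vogelius, \emph{Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients}, Arch. Ration. Mech. Anal., 153 (2000), pp.~91--151.

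\bibitem{Li88} G.~M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal., 12 (1988), pp.~1203--1219.

\bibitem{Tr71} N.~S. Trudinger, \emph{On the regularity of generalized solutions of linear, non-uniformly elliptic equations}, Arch. Rational Mech. Anal., 42 (1971), pp.~50--62.

\end{thebibliography}

\end{document}
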